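# Open homomorphisms between tame fundamental groups of affine curves in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open homomorphism between the tame fundamental groups of two affine hyperbolic curves of the same type over $\overline{\mathbb F}_p$ is induced by a unique isomorphism of schemes. This settles the weak Hom-version conjecture at all closed points of the moduli of affine hyperbolic curves, in every genus and every characteristic $p>0$.

**Contents**

- §0. Introduction
- §1. Review of Generalised Hasse–Witt Invariants and Theta Divisors
- §2. Known Results on Inertia, Frobenius and Torsion Points
- §3. Homomorphisms between Tame Fundamental Groups
- §4. Transport of a Divisor
- §5. Rigidity of Torsion Groups
- §6. Proof of the Main Theorems

## §0. Introduction

Let $U$ be an affine hyperbolic curve of type $(g,n)$ over an algebraically closed field of characteristic $p>0$. Thus $U$ is the complement of $n\ge1$ points, the cusps, in a proper smooth connected curve of genus $g$, and $2g-2+n>0$. The tame fundamental group $\pi_1^t(U)$ is finitely generated, and its maximal pro-prime-to-$p$ quotient is free of rank $2g+n-1$ (cf. [SGA1]). This quotient does not depend on the moduli of $U$, but the whole group does.

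Let $M_{g,n}$ be the coarse moduli space over $\mathbb F_p$ of such curves, with unordered cusps. Each point $x\in M_{g,n}$ determines a group $\pi_1^t(x)$, and for $y\in\overline{\{x\}}$ there is a surjective specialisation homomorphism $\pi_1^t(x)\to\pi_1^t(y)$. Tamagawa's **weak Isom-version conjecture** (cf. [T1], Conjecture 2.2) predicts that $\pi_1^t(x)$ determines $x$. The following is proven in [T2] and [T3]. Its first part extends work of Raynaud [R2] and Pop–Saïdi [PS].

**Theorem A.** *Only finitely many closed points of $M_{g,n}$ have a given tame fundamental group. If $g=0$, at most one does.*

For once-punctured elliptic curves, see Sarashina [Sa]. Hu, Yang and Zong [HYZ] proposed that these groups also determine the topology of the moduli space.

**Weak Hom-version Conjecture.** There is an open continuous homomorphism $\pi_1^t(x)\to\pi_1^t(y)$ if and only if $y\in\overline{\{x\}}$.

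For smooth curves this is equivalent to Yang's homeomorphism conjecture (cf. [Y]). The main result of [HYZ] is the following, and the type $(1,1)$ is announced in [Y].

**Theorem B.** *The conjecture holds if $g=0$ and $x$ is closed.*

We remove the restriction on the genus (cf. Theorem 3.3).

**Theorem C.** *The weak Hom-version conjecture holds for every closed point $x\in M_{g,n}$, for all $g\ge0$ and $n\ge1$ with $2g-2+n>0$.*

In fact we determine all the homomorphisms in question.

**Theorem D.** *Let $U,U'$ be affine hyperbolic curves of the same type over $\overline{\mathbb F}_p$. Then every open continuous homomorphism $\pi_1^t(U)\to\pi_1^t(U')$ is an isomorphism. Up to conjugation, it is induced by a unique isomorphism of schemes $U\to U'$.*

No relation between the $p$-ranks of the two curves, or of their covers, is assumed. Theorem D contains the weak Isom-version conjecture for affine curves over $\overline{\mathbb F}_p$. We do not treat the cases $n=0$ and $x$ non-closed, which the conjecture of [HYZ] also covers.

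A surjection of tame fundamental groups yields only inequalities between Hasse–Witt invariants. These say that the induced map on prime-to-$p$ torsion points of Jacobians sends Raynaud's theta divisor $\Theta$ into $\bigcup_{i\in\mathbb Z}p^i\Theta'$, a union which is too large to be useful. We use the $p$-adic digits of the ramification at the cusps to steer Frobenius orbits around theta divisors, and obtain a divisor which is sent into finitely many divisors. We then show that this one-sided condition forces compatibility with Frobenius, and conclude by a theorem of Saïdi and Tamagawa over finite fields.

In §1 and §2 we collect the results that we quote. In §3 we state the main theorems and three propositions on which they rest. These propositions are proven in §4 and §5, and the theorems in §6.

## §1. Review of Generalised Hasse–Witt Invariants and Theta Divisors

Throughout, $k=\overline{\mathbb F}_p$, varieties are over $k$, and homomorphisms of profinite groups are continuous. For a subset $Z$ of an abelian variety $A$, we write $Z\{p'\}$ for its set of $k$-points of order prime to $p$. Multiplication by $p$ is bijective on $A\{p'\}$, with inverse $p^{-1}$. A curve $C$ **generates** $A$ if $C-C$ does. We use two standard facts about a closed subset $Z\subsetneq A$.

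**(1.1)** For $N$ prime to $p$, every translate of $Z$ contains $O(N^{2\dim A-2})$ points of $A[N]$, uniformly in the translate.

**(1.2)** If $Z$ is irreducible and $C$ is an irreducible generating curve, then $\dim(Z+C)=\dim Z+1$.

Principal polarisations are denoted by $\theta$. They identify the numerical class of a divisor $W$ with a symmetric endomorphism $\beta_W$, whose eigenvalues are non-negative if $W$ is effective.

Let $U=X-S$ be an affine hyperbolic curve, with $X$ proper of genus $g$ and Jacobian $J_X$. Write $\Pi_U$ for the maximal pro-prime-to-$p$ quotient of $\pi_1^t(U)$. The **generalised Hasse–Witt invariant** of a character $\chi:\Pi_U\to k^\times$ is
$$\gamma(\chi)=\dim_kH^1(\pi_1^t(U),k(\chi)).$$

A **letter of weight $d$** is a divisor $D$ supported on $S$, of degree $(p-1)d$, with coefficients in $\{0,\dots,p-1\}$. Let $F$ be the absolute Frobenius, and set $B_D=F_*\mathcal O_X(D)/\mathcal O_X$. For a line bundle $L$ we have
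$$0\to L\to F_*(L^p(D))\to B_D\otimes L\to0. \tag{1.3}$$
If $\deg L=-d$, then $B_D\otimes L$ has Euler characteristic zero. Put
$$\Theta_D=\{L\in\operatorname{Pic}^{-d}X: H^0(B_D\otimes L)\ne0\},\qquad B=B_0,\qquad\Theta_X=\Theta_0.$$
If $\Theta_D\neq\operatorname{Pic}^{-d}X$, then $\Theta_D$ is the support of a canonical effective divisor of class $(p-1)\theta$ (cf. [R1], §1.8).

**Theorem 1.1.** *If $d\le1$, then $\Theta_D\ne\operatorname{Pic}^{-d}X$.*

*Proof.* See [R1], Théorème 4.1.1, for $d=0$, and [T2], Theorem 2.5, for $d=1$. ∎

Let $\mathcal A_U$ be the group of pairs $(L,\Delta)\in\operatorname{Pic}X\times\mathbb Z_{(p)}^S$ such that $L^N\simeq\mathcal O(-N\Delta)$ for some $N$ prime to $p$ with $N\Delta$ integral. Kummer theory attaches to such a pair a character $\chi$, whose restrictions to the inertia groups are given by $\Delta\bmod\mathbb Z^S$. The map $(L,\Delta)\mapsto(\chi,\Delta)$ identifies $\mathcal A_U$ with the group of all pairs $(\chi,\Delta)$ related in this way. The signs in this correspondence are chosen so that the following standard statement holds.

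**Proposition 1.2.** *Let $(D_i)_{i\ge0}$ be a periodic sequence of letters of weight $d\ge1$, and put $\Delta=\sum_ip^{-i-1}D_i$. Let $(L_0,\Delta)\in\mathcal A_U$ have character $\chi$, and define $L_{i+1}=L_i^p(D_i)$. Let $e$ be the number of coefficients of $\Delta$ equal to $1$, diminished by one if $\chi$ is trivial. Then*
$$\gamma(\chi)+e\le g-1+d,$$
*with equality if and only if $L_i\notin\Theta_{D_i}$ for all $i$.*

*Proof.* The pair $(L_i,\sum_jp^{-j-1}D_{i+j})$ has character $\chi^{p^i}$, so $(L_i)$ is periodic. The spaces $H^1(L_i)$ have dimension $g-1+d$. By (1.3), the map $H^1(L_i)\to H^1(L_{i+1})$ is bijective exactly when $L_i\notin\Theta_{D_i}$. It suffices to show that the eventual rank of the composites is $\gamma(\chi)+e$.

Suppose that all coefficients of $\Delta$ are less than $1$. Then the $H^1(L_i)$ are eigenspaces in $H^1(X_\chi,\mathcal O)$, where $X_\chi$ is the cyclic cover defined by $\chi$, and our maps are induced by Frobenius. The part of $H^1(X_\chi,\mathcal O)$ on which Frobenius is bijective is $H^1(X_\chi,\mathbb F_p)\otimes k$. Hence the rank is $\gamma(\chi)$.

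In general, let $E$ be the set of cusps with coefficient $1$. Use the sequences $0\to L_i\to L_i(E)\to L_i(E)|_E\to0$, on whose last terms Frobenius is bijective. ∎

## §2. Known Results on Inertia, Frobenius and Torsion Points

A cuspidal inertia subgroup $I$ of $\pi_1^t(U)$ or $\Pi_U$ is canonically isomorphic to $\widehat{\mathbb Z}^{p'}(1)$, so that $I\otimes\mathbb Q/\mathbb Z=k^\times$.

**Theorem 2.1.** *Let $U,U'$ be affine hyperbolic curves of the same type, and let $\phi:\pi_1^t(U)\to\pi_1^t(U')$ be surjective. Then the images of the inertia subgroups of $\pi_1^t(U)$ are exactly the inertia subgroups of $\pi_1^t(U')$. For each inertia subgroup, the induced map $k^\times\to k^\times$ is the restriction of a field automorphism.*

*Proof.* See [HYZ], §3 of the arXiv version, or [Y], Theorem 0.4. ∎

**Theorem 2.2.** *Every isomorphism between the geometrically pro-prime-to-$p$ fundamental groups of two hyperbolic curves over finite fields of characteristic $p$ is induced by an isomorphism of schemes between the corresponding profinite coverings.*

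*Proof.* See [ST], Corollary 3.10. ∎

**Theorem 2.3.** *Let $l\ne p$ be prime. The Zariski closure of any set of $l$-power torsion points of an abelian variety over $k$ is a finite union of translates of abelian subvarieties.*

*Proof.* See [B]. ∎

## §3. Homomorphisms between Tame Fundamental Groups

Let $U=X-S$ and $U'=X'-S'$ be affine hyperbolic curves. An open subgroup of $\Pi_U$ is the group $\Pi_V$ of the corresponding cover $V$, so $\gamma$ is defined on its characters.

**Definition 3.1.** An isomorphism $\varphi:\Pi_U\to\Pi_{U'}$ is **monotone** if the following hold.

(i) It induces a bijection between the sets of inertia subgroups, and the identity of $\widehat{\mathbb Z}^{p'}(1)$ on each of them.

(ii) We have $\gamma(\chi\circ\varphi)\ge\gamma(\chi)$ for every character $\chi$ of every open subgroup of $\Pi_{U'}$.

**Theorem 3.2.** *Every monotone isomorphism is induced by a unique $k$-isomorphism between the pro-prime-to-$p$ universal coverings of $U$ and $U'$.*

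Our main result is the following consequence.

**Theorem 3.3.** (i) *If $U$ and $U'$ have the same type, then the natural map*
$$\operatorname{Isom}_{\rm schemes}(U,U')\longrightarrow\operatorname{Hom}^{\rm open}(\pi_1^t(U),\pi_1^t(U'))/\operatorname{Inn}\pi_1^t(U')$$
*is bijective.*

(ii) *Let $x,y\in M_{g,n}$, with $n\ge1$ and $x$ closed. If $y\ne x$, then there is no open homomorphism $\pi_1^t(x)\to\pi_1^t(y)$, and some finite quotient of $\pi_1^t(y)$ is not a quotient of $\pi_1^t(x)$.*

A monotone isomorphism identifies $S$ with $S'$ and $\mathcal A_U$ with $\mathcal A_{U'}$, preserving $\Delta$. Taking $\Delta=0$, we obtain an isomorphism
$$\psi:J_X\{p'\}\to J_{X'}\{p'\}.$$
It respects the Weil pairings up to a scalar, since these are cup products for the prime-to-$p$ fundamental groups of $X$ and $X'$. It also commutes with pull-back and norm along corresponding covers.

**Definition 3.4.** Let $A,A'$ be principally polarised abelian varieties of the same dimension $g\ge2$. A **$p'$-divisor** is a prime divisor numerically equivalent to $m\theta$, with $m$ an integer prime to $p$. Let $Z\subset A$ be a $p'$-divisor. A group isomorphism $\psi:A\{p'\}\to A'\{p'\}$ is **$Z$-admissible** if
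$$\psi(Z\{p'\})\subset\bigcup_jp^{i_j}\bigl(Z_j'\{p'\}\bigr)$$
for finitely many $p'$-divisors $Z_j'\subset A'$ and integers $i_j\ge0$.

Theorem 3.2 follows from the next three propositions. We write $\sigma_q$ for the $q$-th power automorphism of $k$, acting on the points of varieties defined over $\mathbb F_q$.

**Proposition 3.5.** *Assume that $X$ has genus at least $2$ and that $\#S\ge p-1$. Let $\varphi_1,\varphi_2:\Pi_U\to\Pi_{U'}$ be monotone. Then there is a $p'$-divisor $Z\subset J_X$ for which both induced maps $\psi_1,\psi_2$ are $Z$-admissible.*

**Proposition 3.6.** *Fix models of $A,A'$ over a finite field. Every $Z$-admissible isomorphism which respects the Weil pairings up to a scalar commutes with $\sigma_Q$ for some power $Q>1$ of $p$.*

**Proposition 3.7.** *Let $\psi_1,\psi_2$ be $Z$-admissible, and put $\tau=\psi_2\psi_1^{-1}$. Assume that $\tau$ preserves the Weil pairings, and that $\nu\tau=\nu$ for a surjective homomorphism $\nu$ from $A'$ to an abelian variety of positive $p$-rank. Then $\tau$ is induced by an automorphism of $(A',\theta)$.*

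Bogomolov–Korotiaev–Tschinkel [BKT] and Zilber [Z] proved rigidity theorems for isomorphisms $J_X(k)\to J_{X'}(k)$ which map $X(k)$ bijectively onto $X'(k)$. Those theorems do not apply here, as we have only the prime-to-$p$ torsion and only an inclusion. We borrow from [BKT] the idea of climbing a tower of finite fields by means of traces.

## §4. Transport of a Divisor

In this section we prove Proposition 3.5. We begin with two lemmas. Part (i) of the first goes back to [R1].

**Lemma 4.1.** *Let $X$ be a proper smooth curve of genus $g\ge2$, and let $e\ge1$. As the prime $\ell$ tends to infinity, all but $O(\ell^{2g-1})$ points $\xi\in J_X[\ell]$ define a connected cyclic étale cover $f:Y\to X$ with the following properties.*

(i) *$J_Y/f^*J_X$ is ordinary.*

(ii) *The gonality of $Y$ exceeds $e$.*

(iii) *For general $a\in J_Y$, the set $\{x\in J_X:a+f^*x\in\Theta_Y\}$ is a non-empty union of $p'$-divisors.*

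*Proof.* Write $G$ for the Galois group. Property (i) holds if no non-zero multiple of $\xi$ lies in $\Theta_X$, so (1.1) applies.

(ii) Suppose that $Y$ has a non-constant function of degree at most $e$. Its $G$-conjugates generate the function field of a curve $Y_1$, and at most $e$ of them suffice. By Castelnuovo's inequality, the genus of $Y_1$ is bounded in terms of $e$. For $\ell>e$ the group $G$ acts freely on $Y_1$, since the fibres of $Y\to Y_1$ have at most $e$ points. For large $\ell$ this forces $Y_1$ to have genus one. Then $\xi$ is pulled back along the map $X\to Y_1/G$, of degree at most $e$. Hence $\xi$ lies on one of finitely many elliptic curves in $J_X$.

(iii) Let $W$ be a component of $\Theta_Y$, and let $\beta$ be the class of the union of its $G$-conjugates. Then $\beta$ commutes with $G$ and has eigenvalues in $[0,p-1]$. Put $\beta_0=f_*\beta f^*/\ell$. This is a symmetric element of $\operatorname{End}(J_X)[1/\ell]$, with eigenvalues in $[0,p-1]$, and $\beta_0f_*=f_*\beta$.

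Consequently $\beta_0$ preserves the sublattice $H_\xi=f_*T_\ell J_Y$ of index $\ell$ in $H=T_\ell J_X$. The alternating form on $H$ attached to $\beta_0$ is integral on $H_\xi\times H$. As $H/H_\xi$ is cyclic, it is integral on $H\times H$. Thus $\beta_0\in\operatorname{End}(J_X)$, and $\beta_0$ belongs to a finite set independent of $\ell$.

Since $\beta_0$ is symmetric and preserves $H_\xi$, the point $\xi$ is an eigenvector of $\beta_0$. A non-scalar endomorphism remains non-scalar on $J_X[\ell]$ for large $\ell$, and then has $O(\ell^{2g-1})$ eigenvectors. Excluding these, we get $\beta_0=b\in\{0,\dots,p-1\}$. The conjugates of $W$ have the same class on $J_X$. Hence this class is $m\theta$ with $m\in\{b,\ell b\}$, and either $m=0$ or $p\nmid m$.

The variety $\{(a,x):a+f^*x\in W\}\simeq W\times J_X$ is irreducible. The components of its geometric generic fibre over $J_Y$ are therefore conjugate, hence numerically equivalent. If $m=0$ there are none. Otherwise each has class $m'\theta$ with $m'\mid m$. The same holds for a general closed fibre. Finally, the set in (iii) is non-empty because $\Theta_Y$ is ample. ∎

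Let $Q>1$ be a power of $p$. We call $u\in\mathbb Z_{(p)}$ **$Q$-binary** if $u=\sum_{j\ge1}\epsilon_jQ^{-j}$ for a periodic sequence $\epsilon_j\in\{0,1\}$.

**Lemma 4.2.** *Let $A$ be an abelian variety, and let $c_1,\dots,c_n:\mathbb Z_{(p)}/\mathbb Z\to A(k)$ be homomorphisms whose images generate a Zariski dense subgroup. For every closed $\Omega\subsetneq A$ there are $Q$-binary numbers $u_i$ such that $Q^j\sum_ic_i(u_i)\notin\Omega$ for all $j\ge0$.*

*Proof.* We argue by induction on $a=\dim A$, for all $Q$ at once. The case $a=0$ is trivial. Otherwise we may assume that $c=c_1$ is non-zero on $\mathbb Q_l/\mathbb Z_l$, for some prime $l\neq p$.

Put $K=2^{a+1}$ and $s=aK$. Choose $R=Q^e$ with $e>s$ and $R\equiv1\bmod l^2$. If $w_0,\dots,w_s$ are $R$-binary, then $\sum Q^iw_i$ is $Q$-binary. After replacing $\Omega$ by $\bigcup_{0\le i<e}[Q^i]^{-1}\Omega$, we need only consider orbits under $R$.

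Set $\Phi_j=(R^{l^j}-1)/(R^{l^{j-1}}-1)$. The integer $\Phi_j/l$ is prime to $l$, and $R$ has order $l^j$ modulo each of its prime factors. For a finite set $I\subset\{1,\dots,t\}$, the number
$$w_I=\frac1{(R-1)\prod_{j\in I}\Phi_j}=\frac{\prod_{j\le t,\ j\notin I}\Phi_j}{R^{l^t}-1}$$
is $R$-binary, since the last numerator is a sum of distinct powers $R^i$ with $i<l^t$. Each $R^iw_I$ is congruent modulo $\mathbb Z$ to an $R$-binary number. Put $h_j=c(l/\Phi_j)$, and let $H$ be the finite group generated by $c(1/(l(R-1)))$.

Call a set of positive integers *thick* if its intersections with the intervals $[j,2j]$ have unbounded size. A finite union of sets which are not thick is not thick. Choose an abelian subvariety $A_1$, minimal such that $\{j:h_j\in A_1\}$ is thick. If $A_1\ne0$, put $A_2=A_1$. If $A_1=0$, let $A_2$ be the closure of $c(\mathbb Q_l/\mathbb Z_l)$. In both cases $A_2$ is a non-zero abelian subvariety.

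*Claim.* For every closed $\Omega_2\subsetneq A_2$ there are $R$-binary numbers $w_1,\dots,w_s$ and a point $y\in A_2$ such that $c(\sum_{i=1}^sQ^iw_i)\in y+H$ and the $R$-orbit of $y$ avoids $\Omega_2$.

Suppose first that $A_1=0$. The differences of the elements of any infinite subset of $c(\mathbb Q_l/\mathbb Z_l)$ generate this group. By Theorem 2.3, its intersection with $\Omega_2$ is therefore finite. Take $w_1=w_I$, where $h_j=0$ for all $j\in I$, and take the other $w_i$ to be zero. The prime-to-$l$ part of $c(Qw_I)$ lies in $H$. The order of its $l$-part $y$ tends to infinity with $\#I$ and is constant along the orbit. The claim follows.

Suppose next that $A_1\ne0$. Consider the smallest family of subvarieties which contains the components of $\Omega_2$ and, with each member $V$, the components of all $V\cap(V+b)$, $b\in A_1$. Its members have bounded degree. Their reduced stabilisers thus have bounded degree, and so form a finite list of proper subgroups of $A_1$. Add the zero subgroup to this list.

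By minimality, there are arbitrarily large $j_0$ and distinct $j_1,\dots,j_s\in[j_0,2j_0]$ such that each $h_{j_i}$ lies in $A_1$ but in no identity component of a listed subgroup. The prime factors of the order of $h_{j_i}$ exceed $l^{j_0}$. So for large $j_0$ it lies in no listed subgroup.

Choose $w_i\equiv R^{t_i}w_{\{j_i\}}$, with the $t_i$ independent and uniformly distributed modulo $l^{j_i}$. Up to an element of $H$, the point $c(Q^iw_i)$ is a uniformly distributed point $y_i$ of the $R$-orbit of a generator of $\langle h_{j_i}\rangle$. Group the $y_i$ into $a$ sums $\zeta_1,\dots,\zeta_a$ of $K$ terms each. The $y_i$ have coprime orders, and their orbits keep their lengths $l^{j_i}$ modulo each listed subgroup. Hence each $\zeta_i$ lies in a given coset of a listed subgroup with probability at most $\eta=l^{-Kj_0}$.

For $V$ in our family with $\dim V\le i<a$, we have, uniformly in $b$,
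$$\Pr(\zeta_1+\dots+\zeta_{i+1}\in V+b)=O(\eta^{2^{-i}}).$$
This is clear for $i=0$. For $i>0$, let $\zeta'$ be an independent copy of $\zeta_{i+1}$. By Cauchy–Schwarz, the square of the left side is at most
$$\Pr\bigl(\zeta_1+\dots+\zeta_i\in(V+b-\zeta_{i+1})\cap(V+b-\zeta')\bigr).$$
The two translates coincide with probability at most $\eta$. Otherwise their intersection has smaller dimension, and induction on $i$ applies.

Thus $y=\sum y_i$ lies in $\Omega_2$ with probability $O(l^{-4j_0})$. Its distribution is $R$-invariant, and its orbit has at most $l^{2j_0}$ points. For large $j_0$, some choice of the $t_i$ proves the claim.

Now apply the induction hypothesis to $A/A_2$ and $R$. We obtain $R$-binary numbers $u_i$ such that, with $y_0=\sum c_i(u_i)$, none of the cosets $R^jy_0+h+A_2$, $h\in H$, lies in $\Omega$. Apply the claim to the finite union
$$\Omega_2=A_2\cap\bigcup_{j,h}(\Omega-R^jy_0-h),$$
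and replace $u_1$ by $u_1+\sum_{i=1}^sQ^iw_i$. ∎

*Proof of Proposition 3.5.* Let $g$ be the genus of $X$. Choose a prime $\ell>\max(p,2g)$ and a point $\xi\in J_X[\ell]$ such that $\xi$, $\psi_1\xi$ and $\psi_2\xi$ satisfy Lemma 4.1 with $e=2(p-1)(g+2)$.

Fix for the moment $\varphi\in\{\varphi_1,\varphi_2\}$. Let $f:Y\to X$ and $f':Y'\to X'$ be the corresponding covers, and write $\psi$ also for the map $J_Y\{p'\}\to J_{Y'}\{p'\}$. We identify the cusps of $Y$ and $Y'$. Choose a set $E$ of $g$ cusps, and put $D_*=(p-1)E$. On both curves we identify $\operatorname{Pic}^{-g}$ with the Jacobian by adding $E$. Then $\Theta_{D_*}=\Theta_Y$ and $\Theta'_{D_*}=\Theta_{Y'}$, since $B_{D_*}(-E)\simeq B$. Let $\mathcal D$ be the set of letters $D$ of weight $g$ with $\Theta_D'\ne J_{Y'}$.

**Lemma 4.3.** *The set $\Sigma=\bigcap_{D\in\mathcal D}\Theta'_D$ has codimension greater than $g$.*

*Proof.* Let $D_1$ be a sum of $p-1$ distinct cusps of $X'$, and put $D_2=f'^*D_1$. The cohomology of $B_{D_2}\otimes f'^*M$ is the direct sum of that of the twists of $B_{D_1}\otimes M$ by the multiples of $\psi\xi$. Theorem 1.1 therefore gives $\Theta'_{D_2}\ne\operatorname{Pic}^{-\ell}Y'$.

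Consider $L\in\operatorname{Pic}^{-g}Y'$. If $H^0(B\otimes L)\ne0$, then adding any effective divisor of degree $g$ to $L$ gives a point of $\Theta_{Y'}$. If $H^1(B_{D_2}\otimes L)\ne0$, then subtracting any effective divisor of degree $\ell-g$ gives a point of $\Theta'_{D_2}$. By (1.2), both conditions define sets of codimension greater than $g$.

Outside these two sets, $H^1(B\otimes L)$ has dimension $(p-1)g$, and the connecting map
$$\bigoplus_{P\in D_2}k\simeq H^0((B_{D_2}/B)\otimes L)\longrightarrow H^1(B\otimes L)$$
is surjective. Choose $(p-1)g$ summands whose images form a basis. The corresponding letter $D$ satisfies $H^0(B_D\otimes L)=0$. ∎

**Lemma 4.4.** *Let $W$ be a translate of a component of $\Theta'_D$, with $D\in\mathcal D$. Then the images $[p^j]W$, $j\ge0$, are pairwise distinct.*

*Proof.* Otherwise some $W_1=[p^j]W$ satisfies $[n]W_1=W_1$, where $n>1$ is a power of $p$. Let $\bar A$ be the quotient of $J_{Y'}$ by the reduced stabiliser of $W_1$, let $\bar W_1$ be the image of $W_1$, and let $r$ be the $p$-rank of $\bar A$. The divisor $[n]^*\bar W_1\equiv n^2\bar W_1$ contains $n^r$ distinct translates of $\bar W_1$, so $r\le2$. By Lemma 4.1(i), $\dim\bar A\le g+2$.

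The stabilisers of $W$ and $W_1$ have the same identity component. So the image of $\beta_W$ has dimension at most $g+2$, and
$$0<W\cdot Y'=\tfrac12\operatorname{Tr}\beta_W\le(p-1)(g+2).$$
Since $|2W|$ has no base points, this contradicts Lemma 4.1(ii). ∎

Let $\Lambda$ be the group of divisors of degree zero supported on the cusps, and let $\mathcal C\subset J_{Y'}(k)$ be the finite group of their classes. The next statement is the main step.

**Proposition 4.5.** *There are an integer $\mu\ge0$ and a closed subset $P\subset J_{Y'}$ of codimension at least two with the following property. Let $x\in\Theta_Y\{p'\}$ and $y=\psi x$, and assume that $p^iy\notin\Sigma+\mathcal C$ for all $i$. Then $y\in P$, or $p^{-i}y\in\Theta_{Y'}$ for some $0\le i\le\mu$.*

*Proof. Step 1: the use of monotonicity.* Put $\Lambda_{(p)}=\Lambda\otimes\mathbb Z_{(p)}$. Let $b:\Lambda_{(p)}\to J_Y[p^\infty](k)$ be the linear extension of the $p$-primary part of the class map. For $\delta\in\Lambda_{(p)}$, the pair $(-b(\delta),\delta)$ belongs to the group $\mathcal A$ of §1 for our cover. It corresponds under $\varphi$ to a pair $(-c(\delta),\delta)$. This defines a homomorphism $c:\Lambda_{(p)}\to J_{Y'}(k)$.

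Let $(D_i)_{i\ge0}$ be a periodic sequence in $\mathcal D$. Put
$$\delta=\sum_ip^{-i-1}(D_i-D_*),\qquad z_0=y-c(\delta),\qquad z_{i+1}=pz_i+[D_i-D_*].$$
Apply Proposition 1.2 to the pair $(x-b(\delta)-E,\ \delta+E)$ and to its image under $\varphi$. Monotonicity gives
$$z_i\notin\Theta'_{D_i}\ \text{for all }i\quad\Longrightarrow\quad x-b(\delta)\notin\Theta_{D_0}. \tag{4.1}$$

*Step 2: the choice of $\mu$ and $P$.* Let $m\ge1$ annihilate $\mathcal C$, $b(\Lambda_{(p)})$ and $c(\Lambda)$. Let $\Lambda_1$ be the group generated by the $m(D-D_*)$, $D\in\mathcal D$. Define the *value* of a finite word $D_0\cdots D_{t-1}$ in $\mathcal D$ to be $\sum_ip^{t-1-i}(D_i-D_*)$.

There are an integer $\lambda$ and positive multiples $n_D$ of $m$ with the following property. For every word there is $v\in\Lambda_1$ such that, for any $\epsilon_D\in\{0,1\}$, the word can be continued by $\lambda$ letters to a word of value
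$$v+\sum_D\epsilon_Dn_D(D-D_*). \tag{4.2}$$
Indeed, write $m=m_pm'$ with $m_p$ a power of $p$ and $p\nmid m'$. Choose $\rho\ge1$ with $m_p\mid p^\rho$ and $p^\rho\equiv1\bmod m'$. For each $D$, reserve $2m$ positions in the continuation whose place values are positive powers of $p^\rho$. Putting $D$ in a suitable number of the first $m$ of them makes the coefficient of $D-D_*$ divisible by $m$. Putting $D$ in none or all of the other $m$ gives the two choices of $\epsilon_D$. All remaining positions receive $D_*$.

Set
$$\Xi=\bigcup_{j=1}^\lambda\ \bigcup_{D\in\mathcal D}[p^j](\Theta_D'+\mathcal C).$$
By Lemma 4.4, we can choose $\mu$ such that $P=\Xi\cap[p^\mu]\Xi$ has codimension at least two.

*Step 3: construction of blocks.* Suppose that the conclusion fails for $x$. Then $y\notin[p^h]\Xi$ for some $h\in\{0,\mu\}$. Choose $t>\mu+\lambda$ with $p^ty=y$, and put $Q=p^t$. We construct words of length $t$ for which the sequence
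$$\bar z_0=y,\qquad\bar z_{i+1}=p\bar z_i+[D_i-D_*]$$
satisfies $\bar z_i\notin\Theta'_{D_i}$ for $i<t$, and $\bar z_t=y$. Note that $\bar z_i\in p^iy+\mathcal C$ for every word.

Take $D_0=D_*$, which is allowed as $y\notin\Theta_{Y'}$. For $0<i<t-h-\lambda$ we have $\bar z_i\notin\Sigma$, so a suitable letter $D_i$ exists. Fix these choices. In the next $\lambda$ positions every letter of $\mathcal D$ is suitable, because $y\notin[p^h]\Xi$. There we use any of the continuations (4.2), and arrive at $\bar z_{t-h}=p^{-h}y$. Finally, append $h$ copies of $D_*$. This is allowed because $p^{-i}y\notin\Theta_{Y'}$ for $0\le i\le\mu$. We call the resulting words *blocks*. Their values are $p^h$ times (4.2).

*Step 4: concatenation.* By concatenating blocks periodically, we can obtain
$$\delta=\delta_0+\sum_Du_D\,p^hn_D(D-D_*),\qquad\delta_0=\frac{p^hv}{Q-1},$$
with arbitrary $Q$-binary numbers $u_D$. We have $b(\delta)=0$ and $z_i=\bar z_i-p^ic(\delta)$.

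Since $c(\Lambda_1)=0$, the group $c(\Lambda_1\otimes\mathbb Z_{(p)})$ is divisible. Its closure is thus an abelian subvariety $A$. This group is generated by the images of the maps
$$c_D:\mathbb Z_{(p)}/\mathbb Z\to A(k),\qquad c_D(u)=c(u\,p^hn_D(D-D_*)).$$
Moreover, $c(\delta_0)\in A$ and $Qc(\delta_0)=c(\delta_0)$.

Let $\Omega$ be the set of $w\in A$ such that $\bar z_i-p^iw\in\Theta'_{D_i}$ for some block and some $0\le i<t$. It is closed and does not contain $0$. Apply Lemma 4.2 to the $c_D$ and to $\Omega-c(\delta_0)$. We obtain numbers $u_D$ such that $Q^jc(\delta)\notin\Omega$ for all $j$. Then $z_i\notin\Theta'_{D_i}$ for all $i$. By (4.1), $x\notin\Theta_Y$, a contradiction. ∎

We return to Proposition 3.5. By Lemmas 4.1(iii) and 4.3, there is a dense open set of points $a'\in J_{Y'}$ such that:

- $a'+f'^*J_{X'}$ does not meet $\Sigma+\mathcal C$;
- the inverse image of $\Theta_{Y'}$ under $x'\mapsto a'+f'^*x'$ is a union of $p'$-divisors;
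- the inverse image of $P$ under this map has codimension at least two.

As in [T2], consider torsion points of order dividing $N=p^t-1$, whose orbits under $p$ have at most $t$ elements. By (1.1), for large $t$ there is $a\in J_Y[N]$ such that every $p^i\psi a$ lies in this open set. We can arrange this for $\varphi_1$ and $\varphi_2$ simultaneously, with $a$ general in the sense of Lemma 4.1(iii).

Let $Z$ be a component of $\{x:a+f^*x\in\Theta_Y\}$. For $x\in Z\{p'\}$, Proposition 4.5 applies to $a+f^*x$. Hence either $p^{-i}\psi x$ lies in one of finitely many $p'$-divisors for some $0\le i\le\mu$, or $\psi x$ lies in a fixed closed set of codimension at least two. By Bertini's theorem, such a set lies in a prime divisor of class $m\theta$ for every large $m$, hence in a $p'$-divisor. This proves Proposition 3.5. ∎

## §5. Rigidity of Torsion Groups

In this section we prove Propositions 3.6 and 3.7. We keep the notation $A,A',g,Z$ of Definition 3.4.

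**Lemma 5.1.** *Let $\alpha:T\to A$ be an isogeny of $p$-power degree. Then $E=\alpha^{-1}(Z)_{\rm red}$ is irreducible. Moreover, $\alpha=F^s\alpha'$, where $F^s:A^{(p^{-s})}\to A$ is an iterated relative Frobenius and $\ker\alpha'$ is the $p$-primary part of the stabiliser scheme of $E$.*

*Proof.* Write $Z\equiv m\theta$. For irreducibility we may assume that $\alpha$ is étale. After dividing by the stabiliser in $\ker\alpha$ of a component, we may also assume that $\alpha^*Z$ is a sum of $n=\deg\alpha$ translates of a prime divisor $E_1$. Euler characteristics give $nm^g=n^g\chi(\mathcal O(E_1))$. Since $g\ge2$ and $p\nmid m$, we get $n=1$.

Now factor $\alpha=F^s\alpha'$ with $d\alpha'\ne0$. After twisting $A$ and $Z$, we may assume that $s=0$. If $\alpha^*Z$ were not reduced, the invariant vector fields in the image of $d\alpha$ would be tangent to $Z$. This is impossible, because $\operatorname{Stab}Z\subset A[m]$ is étale. Hence $E=\alpha^*Z$ and $\operatorname{Stab}E=\alpha^{-1}(\operatorname{Stab}Z)$, whose $p$-primary part is $\ker\alpha$. ∎

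Fix a prime $l\ne p$, and a finite field $\mathbb F_{q_0}$ over which $A,A'$, their polarisations, $Z$, and the points of $A[l]$ are defined. Put $\Gamma_q=A(\mathbb F_q)\{p'\}$. Given $v\ge0$, we consider only powers $q=q_0^n$ with $p^{v+1}\nmid n$. We call $q$ **large** if $n$ is divisible by a large power of $l$. Implied constants may depend on $v$ and on fixed varieties, but not on $q$ or on the group isomorphisms under consideration.

The union of these fields has absolute Galois group $\mathbb Z_p$. So $\Gamma^{(v)}=\bigcup\Gamma_q$ is a direct summand of $A\{p'\}$, and is divisible. The $p$-primary part of $A(\mathbb F_q)$ is bounded, since the prime-to-$p$ part of $\widehat{\mathbb Z}$ acts on $A[p^\infty](k)$ through a finite quotient. Finally, $\Gamma_q$ contains any given $A[l^e]$ when $q$ is large. We use the following estimates, and their analogues for powers of $A$.

**(5.1)** We have $\#(Z\cap\Gamma_q)\gg q^{g-1}$. If $C\subset A$ is a fixed irreducible curve defined over $\mathbb F_q$, and $M\ge1$ is fixed, then $\#(C\cap(x+MA(\mathbb F_q)))\gg q$ for every smooth point $x\in C(\mathbb F_q)$.

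Indeed, apply the Lang–Weil estimate to $[p^s]^{-1}Z$, which is irreducible, and to the unique component of $[M]^{-1}(C-x)$ through $0$.

**(5.2)** For any isomorphism $\psi:A\{p'\}\to A'\{p'\}$, a fixed proper closed subset of $A'$ contains $o(q^g)$ points of $\psi\Gamma_q$.

This follows from (1.1), applied to the cosets of $A'[l^e]$ in $\psi\Gamma_q$.

**(5.3)** A generically finite morphism from an irreducible variety of dimension $d$ takes any $\gg q^d$ rational points to $\gg q^d$ distinct points.

Indeed, its fibres are bounded outside a proper closed subset, which contains $O(q^{d-1})$ of the points. The same argument applies to twisted forms of a product of curves, and to a product of $d$ sets of size $\asymp q$ in a product of $d$ curves.

A **test pair** of level $N$ consists of two curves $C\subset A^N$ and $C'\subset A'^N$ with the following properties. The curve $C$ is irreducible, generates $A^N$, has $0$ as a smooth point, and is defined over all large $\mathbb F_q$. The components of $C'$ each generate $A'^N$, and have proportional numerical classes. An isomorphism $\psi$, applied coordinatewise, **respects** the pair if $\psi(C\{p'\})\subset C'$.

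**Lemma 5.2.** *Any two $Z$-admissible isomorphisms $\psi_1,\psi_2$ respect a common test pair of any given level $N$.*

*Proof.* Put $d=Ng$. For $\mathbf a\in A^{d-1}$, define $C_{\mathbf a}\subset A^N$ by the $d-1$ conditions
$$x_j+a_{j,i}\in Z\quad(1\le j\le N,\ 1\le i<g),\qquad x_1+x_j+a_j\in Z\quad(2\le j\le N).$$

We first check that the product of these divisor classes has positive degree against the pull-back $\beta$ of an ample class from any non-zero quotient of $A^N$. Represent a multiple of $\theta^{g-1}$ by an irreducible generating curve $C_0$, and let $F_j$ be the fibre classes on $C_0^N$. The class $(x_1+x_j)^*\theta$ comes from a nef and big class on $C_0^2$. It therefore exceeds $\epsilon(F_1+F_j)$ by an effective class, for some $\epsilon>0$. As all the classes to be intersected are nef, the degree is at least a positive multiple of
$$\beta\cdot\prod_{j\ge2}(F_1+F_j)=\sum_i\beta\cdot\prod_{j\ne i}F_j>0.$$

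The total space of the $C_{\mathbf a}$ is the irreducible variety $A^N\times Z^{d-1}$. Hence a general $C_{\mathbf a}$ is a curve whose components are numerically equivalent, and they generate $A^N$ by the preceding calculation. Define $C'_{\mathbf a'}$ likewise, replacing $Z$ by the union of all the images $[p^{i_j}]Z_j'$ which occur for $\psi_1$ and $\psi_2$. Each of these images has class proportional to $\theta$. The same argument, applied to each choice of components, shows that a general $C'_{\mathbf a'}$ has the properties required of $C'$.

By (5.1), there are $\gg q^{1+g(d-1)}$ pairs $(x,\mathbf a)$ with coordinates in $\Gamma_q$ and $x\in C_{\mathbf a}$. Those for which $\mathbf a$ is not general are negligible, by irreducibility of the total space. Each general fibre contributes $O(q)$ pairs, of which $O(1)$ are singular points of the reduced fibre. By (5.2), the pairs for which $\psi_1\mathbf a$ or $\psi_2\mathbf a$ is not general are negligible too.

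Choose a remaining pair, for some large $q=q_0^{l^e}$. Let $C$ be the unique component of $C_{\mathbf a}-x$ through $0$, and put $C'=\bigcup_{i=1,2}(C'_{\psi_i\mathbf a}-\psi_ix)$. ∎

The next lemma is a counting argument in the spirit of Larsen–Pink [LP].

**Lemma 5.3.** *Fix a test pair of level $N$, a closed subset $\widetilde C\subset C'\times C'$ of dimension at most one, and $\epsilon>0$. There are finitely many abelian subvarieties $T\subset A'^N\times A'^N$, each projecting isogenously to both factors, with the following property. Suppose that $q$ is large and that two isomorphisms $\psi_1,\psi_2$ satisfy $(\psi_1x,\psi_2x)\in\widetilde C$ for at least $\epsilon q$ points $x\in\Gamma_q^N$. Then $(\psi_1,\psi_2)$ maps a subgroup of bounded index in $\Gamma_q^N$ into one of the $T$.*

*Proof.* Some component of $\widetilde C$ contains $\gg q$ of these pairs. Let $T$ be the abelian subvariety generated by its differences, and put $h=\dim T$. Since the $\psi_i$ are injective, both projections of this component are non-constant. So $T$ surjects onto both factors, and $h\ge Ng$.

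By (1.2) and (5.3), sums of $h$ of our pairs give $\gg q^h$ distinct points in one coset of $T$. They all lie in the image of $\Gamma_q^N$, which has $O(q^{Ng})$ elements. Thus $h=Ng$, and the inverse image of $T$ has bounded index. ∎

The proof of the following lemma is a form of Mumford's gap principle (cf. [M]).

**Lemma 5.4.** *Fix a test pair of level $N$ and an integer $r\ge2$ with $d=Ng\ge4r^2$. Let $W\subset C'^r\times C'^r$ be an irreducible closed subset on which $y_1+\dots+y_r=z_1+\dots+z_r$. Assume that the image of this sum has dimension $r$. Then the image of $(y_i,z_j)$ is a curve for some $i,j$.*

*Proof.* Suppose not. Then any two of the $2r$ coordinates map $W$ dominantly to a product of two curves. Normalise $W$, and let $Y$ be the normalisation of a general complete intersection curve in it. Each coordinate $w$ maps $Y$, with some degree $n_w>0$, to the normalisation $C_w$ of a component of $C'$.

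Let $\iota_w:J_{C_w}\to A'^N$ be the induced surjection, and put $u_w=\iota_ww_*\in\operatorname{Hom}(J_Y,A'^N)$. The polarisation $\iota_w\iota_w^\vee$ of the dual of $A'^N$ depends linearly on the numerical class of $C_w$. So it equals $c_w\alpha$, for a fixed polarisation $\alpha$ and some $c_w>0$. The form $\langle u,u'\rangle=\operatorname{Tr}(uu'^\vee\alpha^{-1})$ is positive definite, and $\langle u_w,u_w\rangle=2dc_wn_w$.

For distinct coordinates $w,w'$, put $\kappa=w_*w'^*$ and $\eta=\iota_w^\vee\alpha^{-1}\iota_{w'}$. Then
$$\langle u_w,u_{w'}\rangle=\operatorname{Tr}(\kappa\eta^\vee),\qquad\operatorname{Tr}(\eta\eta^\vee)=2dc_wc_{w'}.$$
The direct image $\bar Y$ of $Y$ in $C_w\times C_{w'}$ is nef, since $W$ dominates this surface. The Castelnuovo–Severi formula gives
$$\operatorname{Tr}(\kappa\kappa^\vee)=2n_wn_{w'}-\bar Y^2\le2n_wn_{w'}.$$
By Cauchy–Schwarz, $|\langle u_w,u_{w'}\rangle|\le d^{-1/2}\|u_w\|\,\|u_{w'}\|$.

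Now pair the relation $\sum u_{y_i}=\sum u_{z_i}$ with the longest of these $2r$ vectors. We obtain $1\le(2r-1)d^{-1/2}$, a contradiction. ∎

For two isomorphisms $\psi_1,\psi_2$, let $i_q(\psi_1,\psi_2)$ be the index in $\Gamma_q$ of the subgroup on which they agree. Equivalently, it is the order of $(\psi_1-\psi_2)\Gamma_q$.

**Lemma 5.5.** *Fix a test pair as in Lemma 5.4 and $K\ge1$. There is $K'$ such that the following holds for large $q$. If $\psi_1,\psi_2$ respect the pair and $i_q(\psi_1,\psi_2)\le K$, then $i_{q^r}(\psi_1\sigma_q^j,\psi_2)\le K'$ for some $j$.*

*Proof.* Let $M$ be a fixed multiple of $K!$ which annihilates the $p$-primary part of $A(\mathbb F_{q^r})$. By (5.1), there are $\gg q^r$ points $x\in C\cap MA^N(\mathbb F_{q^r})$. The maps $\psi_1,\psi_2$ agree on their traces to $\mathbb F_q$. Hence the points
$$y_i=\psi_1\sigma_q^ix,\qquad z_i=\psi_2\sigma_q^ix\qquad(1\le i\le r)$$
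of $C'$ satisfy $\sum y_i=\sum z_i$. Let $W$ be a component of the locus defined by this equation which contains $\gg q^r$ of these tuples.

Add to the traces of the corresponding points $x$ all sums of $d-r$ points of $C\cap\Gamma_q^N$. By (5.3), applied to a twisted form of the sum map $C^d\to A^N$, we obtain $\gg q^d$ points of $\Gamma_q^N$. If the sum map on $W$ had image of dimension less than $r$, then $\psi_1$ would send all of them into one of finitely many proper closed subsets. This contradicts (5.2).

Thus Lemma 5.4 applies to $W$. For some $j$, the pairs $(\psi_1\sigma_q^jx,\psi_2x)$ lie on a fixed curve for $\gg q^r$ points $x\in\Gamma_{q^r}^N$. By Lemma 5.3, a subgroup of bounded index maps into one of finitely many subvarieties $T$. On $\Gamma_q^N$, the maps $\psi_1\sigma_q^j$ and $\psi_2$ agree up to bounded index. So $T$ contains the $l^e$-torsion of the diagonal, where $e\to\infty$ as $q$ becomes large. For large $q$, therefore, $T$ is the diagonal. ∎

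**Lemma 5.6.** *Fix a test pair of level one. There is a constant $K_v$ such that the following holds for every $K$, when $q$ is large in terms of $K$. If $\psi_1,\psi_2$ respect the pair and $i_q(\psi_1,\psi_2)\le K$, then $i_q(\psi_1,\psi_2)\le K_v$.*

*Proof.* The components of $C'$ have finite stabilisers, as $g\ge2$. So the points $\delta$ for which $C'$ and $C'+\delta$ share a component generate a finite group $H$.

Let $x\in C\cap\Gamma_q$ be a smooth point, and put $\delta=\psi_1x-\psi_2x$. By (5.1), there are $\gg_Kq$ points of $C\cap\Gamma_q$ with the same value of $\psi_1-\psi_2$. Their images under $\psi_1$ lie in $C'\cap(C'+\delta)$. This intersection has a bounded number of isolated points, so $\delta\in H$ for large $q$.

By (5.1) and (5.3), the points $x$ generate a subgroup of $\Gamma_q$ whose index is bounded independently of $K$. The lemma follows. ∎

*Proof of Proposition 3.6.* Choose two test pairs respected by $\psi$, one of level one and one suitable for $r=l$. Let $K_v$ be the constants of Lemma 5.6 for the first pair. Choose $q_1=q_0^{l^e}$ so large that, for all $q=q_1^{l^n}$, Lemma 5.5 applies with $K=K_0$ and Lemma 5.6 applies with the resulting $K'$. Put $\mathcal G=\operatorname{Gal}(k/\mathbb F_{q_1})$.

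Choose a power $Q$ of $q_1$ such that the two curves $C'$, the divisors $Z_j'$ and the points of $\psi\Gamma_{q_1}$ are defined over $\mathbb F_Q$. Set $\psi_2=\sigma_Q\psi$. Then $\psi_2$ and all the $\psi\sigma$, $\sigma\in\mathcal G$, are $Z$-admissible and respect both pairs. Moreover, $i_{q_1}(\psi,\psi_2)=1$.

Apply Lemmas 5.5 and 5.6 alternately. For every $q=q_1^{l^n}$ we obtain $\sigma\in\mathcal G$ with $i_q(\psi\sigma,\psi_2)\le K_0$. This is a closed condition on $\sigma$, and it becomes stronger as $\mathbb F_q$ grows. By compactness, a single $\psi_1=\psi\sigma$ satisfies it for all $n$.

Now fix $v$, and let $r\ge2$ with $p^{v+1}\nmid r$. Choose a test pair suitable for $r$ and respected by $\psi_1,\psi_2$. Apply Lemma 5.5 to this pair, and then Lemma 5.6 to the original pair of level one. For all large $q=q_1^{l^n}$ we obtain $\sigma\in\mathcal G$ with
$$i_{q^r}(\psi\sigma,\psi_2)\le K_v.$$
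The bound does not depend on $r$. By compactness, some $\psi\sigma$ agrees with $\psi_2$ on a subgroup of finite index in $\Gamma^{(v)}$. Since $\Gamma^{(v)}$ is divisible, they agree on all of it.

Letting $v$ grow and using compactness once more, we find $\sigma\in\mathcal G$ with $\sigma_Q\psi=\psi\sigma$. The Weil pairings show that $\sigma$ and $\sigma_Q$ agree on roots of unity. Hence $\sigma=\sigma_Q$. ∎

*Proof of Proposition 3.7.* Choose a test pair of level one respected by $\psi_1,\psi_2$. The map $\nu$ is finite on $C'$, so Lemma 5.3 applies to
$$\widetilde C=\{(y,z)\in C'\times C':\nu y=\nu z\}$$
and to the points of $C\cap\Gamma_q$. By divisibility, one of the resulting subvarieties $T$ contains $(\psi_1,\psi_2)\Gamma^{(v)}$. It is the closure of the image of $A[l^\infty]$, so it does not depend on $v$. Thus $T\{p'\}$ contains the graph of $\tau$. The two groups are equal, being divisible of the same coranks. Hence both projections of $T$ have $p$-power degree, and $\tau$ is induced by a quasi-isogeny.

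The set $\psi_1(Z\{p'\})$ lies in no closed subset of codimension two. Otherwise the $\gg q^g$ points of $(Z\cap\Gamma_q)+(C\cap\Gamma_q)$ would contradict (5.2). By admissibility, there are therefore integers $i_1,i_2$, $p'$-divisors $Z_1',Z_2'$, and a subset $\mathcal X\subset Z\{p'\}$ such that
$$p^{-i_1}\psi_1\mathcal X\ \text{is a dense subset of }Z_1',\qquad p^{-i_2}\psi_2\mathcal X\subset Z_2'.$$

Let $T_1$ be the image of $T$ under $([p^{i_2}],[p^{i_1}])$. Its projections $\alpha_1,\alpha_2$ have $p$-power degree, and $\alpha_2\alpha_1^{-1}=p^{i_1-i_2}\tau$. By Lemma 5.1, the reduced divisors $\alpha_1^{-1}Z_1'$ and $\alpha_2^{-1}Z_2'$ are irreducible. They share a subset dense in the first, so they are equal. The second part of that lemma now gives
$$p^{i_1-i_2}\tau=F^{s_2}\,w\,F^{-s_1},$$
where $w$ is an isomorphism between Frobenius twists of $A'$.

The right side acts bijectively on the étale $p$-adic Tate module of $A'$. By the assumption on $\nu$, it has $p^{i_1-i_2}$ as an eigenvalue there. Hence $i_1=i_2$. Since $\tau$ preserves the Weil pairings, it has degree one, so $s_1=s_2$. Thus $\tau$ is a Frobenius twist of $w$. It is an automorphism of $A'$, and it preserves $\theta$. ∎

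## §6. Proof of the Main Theorems

We use the fact that the $k$-automorphism group of a curve $Y$ of genus at least two acts faithfully on $J_Y\{p'\}$.

*Proof of Theorem 3.2.* A $k$-automorphism of the universal covering which commutes with an open subgroup of $\Pi_U$ acts trivially on the prime-to-$p$ torsion of the Jacobians of all sufficiently deep covers. It is therefore trivial, which proves uniqueness. It follows also that an isomorphism $\tilde u$ of universal coverings which induces $\varphi$ on an open normal subgroup induces $\varphi$ itself. Indeed, $\varphi(s)\tilde us^{-1}=\tilde u$ for all $s\in\Pi_U$, by uniqueness.

We may thus pass to a Galois cover. By Lemma 4.1, we may assume that $X'$ has genus at least two, gonality greater than two and positive $p$-rank, and that $\#S\ge p-1$.

By Propositions 3.5 and 3.6, there are models of $U,U'$ over a field $\mathbb F_Q$ such that $\psi:J_X\{p'\}\to J_{X'}\{p'\}$ commutes with $\sigma_Q$. Let $\Phi,\Phi'$ be the automorphisms of $\Pi_U,\Pi_{U'}$ given by lifts of $\sigma_Q$ to the arithmetic fundamental groups. They preserve the invariants $\gamma$, and both act by $Q$ on $\widehat{\mathbb Z}^{p'}(1)$. Hence
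$$\varphi_1=\varphi,\qquad\varphi_2=\Phi'\varphi\Phi^{-1}$$
are monotone, and they induce the same map on $J_X\{p'\}$. We show that $\alpha=\varphi_2\varphi_1^{-1}$ is inner.

Let $H\subset\Pi_U$ be an open characteristic subgroup, so that $\varphi_1H=\varphi_2H=H'$. Let $Y\to X$ and $f':Y'\to X'$ be the corresponding compactified covers. By Proposition 3.5, the two induced maps $\psi_1,\psi_2:J_Y\{p'\}\to J_{Y'}\{p'\}$ are admissible for a common divisor. The map $\tau=\psi_2\psi_1^{-1}$ satisfies $f'_*\tau=f'_*$ and $\tau f'^*=f'^*$. It respects the Weil pairings up to a scalar, and the second equality shows that this scalar is $1$.

By Proposition 3.7 and Torelli's theorem, $\tau=\pm s_*$ for some $s\in\operatorname{Aut}_k(Y')$. For all $y,y_0\in Y'(k)$ we then have
$$f'(sy)-f'(sy_0)\sim\pm(f'(y)-f'(y_0)).$$
Linearly equivalent effective divisors of degree two on $X'$ are equal. So the sign is $+$, and $f's=f'$. Thus $\alpha$ acts on $J_{Y'}\{p'\}$ as an element of $\Pi_{U'}$.

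By compactness, we can modify $\alpha$ by an inner automorphism so that it acts trivially on all these groups. For $s\in\Pi_{U'}$, the elements $\alpha(s)$ and $s$ then act in the same way on $J_{Y'}\{p'\}$. They are therefore congruent modulo every $H'$, and the modified $\alpha$ is the identity.

We have shown that $\varphi$ is compatible with the outer actions of $\sigma_Q$. So it extends to an isomorphism between the geometrically pro-prime-to-$p$ fundamental groups of the models over $\mathbb F_Q$. By Theorem 2.2, it is induced by an isomorphism of schemes between the universal coverings. This isomorphism is $k$-linear by Definition 3.1(i). ∎

*Proof of Theorem 3.3.* (i) Write $\pi,\pi'$ for the two tame groups, and let $\phi:\pi\to\pi'$ be open. A subgroup of index $d$ in either group has a free maximal pro-prime-to-$p$ quotient of rank $1+d(2g-2+n)$. Comparing ranks, we see that $\phi$ is surjective.

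Let $H'\subset\pi'$ be open and normal, and let $V',V$ be the covers corresponding to $H'$ and $\phi^{-1}H'$. The induced map $\varphi_V:\Pi_V\to\Pi_{V'}$ is a surjection between free pro-prime-to-$p$ groups of the same finite rank. It is therefore an isomorphism.

By Theorem 2.1, $\phi$ acts on each inertia subgroup through an automorphism of $k$. These automorphisms coincide, because the kernel of $\bigoplus_S\widehat{\mathbb Z}^{p'}(1)\to\Pi_U^{\rm ab}$ is the diagonal. After replacing $U'$ by a conjugate under $\operatorname{Aut}(k)$, which is isomorphic to it as a scheme, we may assume that they are trivial. Then each $\varphi_V$ satisfies Definition 3.1(i). It satisfies Definition 3.1(ii) because inflation along a surjection is injective on $H^1$.

By Theorem 3.2, $\varphi_V$ is induced by a unique $k$-isomorphism between the pro-prime-to-$p$ universal coverings of $V$ and $V'$. By uniqueness, this isomorphism is equivariant for $\phi:\pi\to\pi'$. So the set of $\phi$-equivariant $k$-isomorphisms $V\to V'$ is non-empty, and it is finite since the curves are hyperbolic.

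Passing to the limit over $H'$, we obtain an equivariant isomorphism $\varprojlim V\to\varprojlim V'$, lying over an isomorphism $u:U\to U'$. Its target is the universal tame covering of $U'$, so its source is that of $U$. Hence $\phi$ is an isomorphism, and it is induced by $u$.

For injectivity, consider an automorphism of the scheme $U$ which induces an inner automorphism of $\pi$. It is $k$-linear, by its action on inertia. It is then trivial, by the uniqueness in Theorem 3.2.

(ii) Suppose that there is an open homomorphism $\pi_1^t(x)\to\pi_1^t(y)$. For each closed point $z\in\overline{\{y\}}$, compose it with a specialisation homomorphism to $\pi_1^t(z)$. By (i), $z=x$. Thus $\overline{\{y\}}$ has $x$ as its only closed point, and $y=x$.

Finally, suppose that every finite quotient of $\pi_1^t(y)$ is a quotient of $\pi_1^t(x)$. Since $\pi_1^t(x)$ is finitely generated, the sets of its surjections onto these quotients are finite and non-empty. Their inverse limit yields a surjection $\pi_1^t(x)\to\pi_1^t(y)$, so again $y=x$. ∎

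## References

[B] Boxall, J., Sous-variétés algébriques de variétés semi-abéliennes sur un corps fini, in *Number Theory (Paris, 1992–1993)*, London Math. Soc. Lecture Note Ser. 215, 1995, 69–80.

[BKT] Bogomolov, F., Korotiaev, M., Tschinkel, Y., A Torelli theorem for curves over finite fields, Pure Appl. Math. Q. 6 (2010), 245–294.

[HYZ] Hu, Z., Yang, Y., Zong, R., Topology of moduli spaces of curves and anabelian geometry in positive characteristic, Forum Math. Sigma 12 (2024), e33; arXiv:2301.04864.

[LP] Larsen, M., Pink, R., Finite subgroups of algebraic groups, J. Amer. Math. Soc. 24 (2011), 1105–1158.

[M] Mumford, D., A remark on Mordell's conjecture, Amer. J. Math. 87 (1965), 1007–1016.

[PS] Pop, F., Saïdi, M., On the specialization homomorphism of fundamental groups of curves in positive characteristic, in *Galois Groups and Fundamental Groups*, MSRI Publ. 41, 2003, 107–118.

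[R1] Raynaud, M., Sections des fibrés vectoriels sur une courbe, Bull. Soc. Math. France 110 (1982), 103–125.

[R2] Raynaud, M., Sur le groupe fondamental d'une courbe complète en caractéristique $p>0$, Proc. Sympos. Pure Math. 70 (2002), 335–351.

[Sa] Sarashina, A., Reconstruction of one-punctured elliptic curves in positive characteristic by their geometric fundamental groups, Manuscripta Math. 163 (2020), 201–225.

[SGA1] Grothendieck, A., *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224, Springer, 1971.

[ST] Saïdi, M., Tamagawa, A., A prime-to-$p$ version of Grothendieck's anabelian conjecture for hyperbolic curves over finite fields of characteristic $p>0$, Publ. Res. Inst. Math. Sci. 45 (2009), 135–186.

[T1] Tamagawa, A., Fundamental groups and geometry of curves in positive characteristic, Proc. Sympos. Pure Math. 70 (2002), 297–333.

[T2] Tamagawa, A., On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$, in *Galois Groups and Fundamental Groups*, MSRI Publ. 41, 2003, 47–105.

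[T3] Tamagawa, A., Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups, J. Algebraic Geom. 13 (2004), 675–724.

[Y] Yang, Y., Moduli spaces of fundamental groups of curves in positive characteristic I, arXiv:2010.01806.

[Z] Zilber, B., A curve and its abstract Jacobian, Int. Math. Res. Not. 2014, no. 5, 1425–1439.
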